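# Local laws and eigenvector delocalization for Erdős–Rényi graphs down to constant degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the adjacency matrix of the Erdős–Rényi graph on $N$ vertices with expected degree $d$. We prove a local semicircle law in the bulk that requires only that $d$ exceed a large constant. For typical diagonal resolvent entries it holds at all bulk energies and down to the scale $1/N$. Every bulk eigenvector is delocalized unless its eigenvalue is close to an eigenvalue of a graph with $O(d^{-1}\log N)$ vertices. Consequently, if $d\to\infty$ at any speed, all but $o(N)$ eigenvectors have $\ell^\infty$-norm $N^{-1/2+o(1)}$. For $d\ge C\log N$ we obtain the optimal bound $C\sqrt{\log N/N}$. For fixed large $d$ we prove an exact local law, show that the limiting spectral measure has no singular continuous part in the bulk, and show that its absolutely continuous part is carried by eigenvectors of $\ell^\infty$-norm $N^{-1/2+O(1/d)}$. A loss of a small power of $N$ is shown to be unavoidable.

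## 1. Introduction

A local law describes the resolvent of a random matrix on spectral scales close to the eigenvalue spacing. Since the work of Erdős, Schlein and Yau [11], such laws have been the standard route to eigenvector delocalization, and the first step towards universality.

Let $A$ be the adjacency matrix of the graph on $N$ vertices in which each edge is present independently with probability $p=d/N$. Erdős, Knowles, Yau and Yin [10] proved the local semicircle law and complete delocalization for $A$ when $d$ exceeds a power of $\log N$. He, Knowles and Marcozzi [14] reached $d\ge C\log N$. Alt, Ducatez and Knowles [1, 2] reached $d\ge C\sqrt{\log N}$ for bulk energies away from zero. The last three works bound the $\ell^\infty$-norms of eigenvectors by $N^{-1/2+o(1)}$. Recently Henheik and Knowles [15] proved the optimal bound $C\sqrt{\log N/N}$ for $d\ge C(\log N)^2$, together with isotropic estimates and, for slightly larger $d$, bulk universality. They left open whether the optimal bound persists down to $d\gg\log N$.

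For $d\ll\sqrt{\log N}$, small trees produce localized eigenvectors inside the bulk [1]. For fixed $d$, the limiting spectral measure has a dense set of atoms [20]. It also has a continuous part if $d>1$ [8], and Arras and Bordenave [3] showed that it has an absolutely continuous part if $d$ is large. Its full decomposition is part of Problem 1 in [9]. For the finite graph, Jung and Lee [18] found a basis in which most eigenvectors have small $\ell^\infty$-norm. To our knowledge, neither a local law near the scale $1/N$ nor a delocalization bound near $N^{-1/2}$ was known for $d\ll\sqrt{\log N}$. This contrasts with random regular graphs, for which both are known at fixed degree [4, 17].

In this paper we remove the growth condition on $d$ in the bulk. We show that the only obstruction to the local law and to delocalization is resonance with a small subgraph. The exceptional energies are deterministic and explicit. For fixed large $d$, all but $o(N)$ bulk eigenvalues either sit exactly on an atom or have a delocalized eigenvector.

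The proof has three steps.

1. We control most diagonal resolvent entries, with a failure probability exponentially small in the number of eigenvalues in the spectral window.
2. We show that the remaining vertices form small clusters, on which the resolvent equation can be solved.
3. For fixed $d$, we prove a uniqueness theorem for the recursive equation on the limiting tree.

Several ingredients are borrowed. The restriction of the self-consistent equation to typical vertices appears in [1], and the bootstrap over dyadic scales in [5]. Lemma 3.1 uses the Fourier method of Halász [13], and Lemma 3.2 uses Hoeffding's averaging over permutations [16]. The Ward identity is used in [4, 17] to limit correlations between random boundary vertices, as it is in Lemma 4.2. Hyperbolic geometry was applied to tree recursions in [12, 3].

## 2. Definitions and results

Fix $\kappa\in(0,1/2]$ and set
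$$I:=[-2+\kappa,2-\kappa],\qquad \mathbf D:=\{z=E+\mathrm i\eta: E\in I,\ 0<\eta\le1\}.$$
Unless stated otherwise, the positive constants $C,c,C_i,c_i$ depend only on $\kappa$. Throughout, $N$ is large and
$$d_0\le d\le\sqrt N,$$
where $d_0=d_0(\kappa)$ is a large constant.

Let $H:=A/\sqrt d$, $G(z):=(H-z)^{-1}$ and $m:=N^{-1}\operatorname{Tr}G$. Let $\varrho_{sc}$ be the semicircle density and $m_{sc}$ its Stieltjes transform, so that $m_{sc}+1/m_{sc}=-z$. Eigenvectors are real and $\ell^2$-normalized, and eigenvalues are counted with multiplicity. Define
$$\Theta(z):=\frac1N\sum_x\min\{|G_{xx}(z)-m_{sc}(z)|,\,d\}.$$

**Theorem 2.1 (Weak local semicircle law).** For $z\in\mathbf D$ and $1\le t\le cN\eta$,
$$\mathbb P\Big(\Theta(z)>C\Big(\frac1{\sqrt d}+\sqrt{\frac t{N\eta}}\Big)\Big)\le Ce^{-t}.$$

No energy is excluded here, and no logarithm is lost. For fixed $d$ the truncation in $\Theta$ is needed, because $\operatorname{Im}m$ is of order $1/\eta$ at an atom. To remove the truncation we must exclude some energies.

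Let $\Lambda_k$ be the set of numbers $\theta/\sqrt d$, where $\theta$ is an adjacency eigenvalue of a connected graph with at most $k$ vertices and at most one cycle. Put $\Lambda:=\bigcup_k\Lambda_k$. There are at most $4^{j-1}$ unlabelled trees on $j$ vertices, so $|\Lambda_k|\le k^44^k\le e^{3k}$. With a large constant $C_1$, set
$$k_*:=\Big\lfloor \frac{C_1\log N}d\Big\rfloor,\qquad \gamma(z):=\min_{1\le k\le k_*}e^{4k}\operatorname{dist}(z,\Lambda_k).$$
If $k_*=0$, then $\gamma$ and $\operatorname{dist}(\cdot,\Lambda_{k_*})$ are infinite. We have $\gamma(z)\ge\gamma(E)$ and
$$\operatorname{Leb}\{E\in\mathbb R:\gamma(E)\le s\}\le2s.\tag{2.1}$$

**Theorem 2.2 (Local semicircle law).** With probability at least $1-N^{-1/2}$, the following hold for all $z\in\mathbf D$ with $N\eta\ge(\log N)^9$:
$$|m-m_{sc}|\le\frac1N\sum_x|G_{xx}-m_{sc}|\le C\Big(\frac1{\sqrt d}+\sqrt{\frac{\log N}{N\eta}}\Big)+\frac{e^{-cd}}{\gamma(z)^4},\tag{2.2}$$
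$$\frac1N\sum_x|G_{xx}|^2\le C+\frac1{\gamma(z)^4},\qquad \max_x|G_{xx}|\le C+\frac{C(\log N)^3}{\operatorname{dist}(z,\Lambda_{k_*})^2}.\tag{2.3}$$

By (2.1), the last term of (2.2) is exponentially small in $d$ outside a deterministic set of energies whose measure is exponentially small in $d$.

We call $\lambda$ *nonresonant* if $\lambda\in I$ and $\gamma(\lambda)\ge1/\log N$.

**Theorem 2.3 (Delocalization of eigenvectors).**

(i) For each $D>0$ there is $C=C(\kappa,D)$ such that, if $d\ge C\log N$, then with probability at least $1-N^{-D}$ every eigenvector with eigenvalue in $I$ satisfies $\|u\|_\infty\le C\sqrt{\log N/N}$.

(ii) For every $d\ge d_0$, with probability at least $1-N^{-1/2}$ every eigenvector with eigenvalue $\lambda\in I$ satisfies
$$\|u\|_\infty\le\frac{C(\log N)^6}{\sqrt N}\Big(1+\frac1{\operatorname{dist}(\lambda,\Lambda_{k_*})}\Big).\tag{2.4}$$
If $\lambda$ is nonresonant, then moreover
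$$\|u\|_\infty\le(\log N)^8N^{-1/2+4C_1/d},\qquad\|u\|_4^4\le\frac{(\log N)^{23}}N.\tag{2.5}$$

(iii) With the same probability, the number of nonresonant eigenvalues is at least $N\big(\int_I\varrho_{sc}-Cd^{-1/2}-o(1)\big)$.

Part (i) answers the question of [15] for the $\ell^\infty$-norm. A graph with $k$ edges has spectral radius at most $\sqrt{2k}$. Hence $\Lambda_{k_*}\subset[-\kappa/2,\kappa/2]$ if $d\ge C\sqrt{\log N}$, and in that regime (2.4) replaces the factor $N^{o(1)}$ of [1] by $(\log N)^6$. Letting $\kappa\to0$ slowly in (ii) and (iii) gives the following.

**Corollary 2.4.** Suppose that $d\to\infty$, at any speed. With probability $1-o(1)$, all but $o(N)$ vectors of any orthonormal eigenbasis satisfy $\|u\|_\infty\le N^{-1/2+o(1)}$.

Now let $d$ be fixed, and let $\mathbb T$ be the Galton–Watson tree with root $o$ and Poisson($d$) offspring. We use the following standard consequences of local convergence [6, 7]. The adjacency operator of $\mathbb T$ is almost surely essentially self-adjoint. Divide it by $\sqrt d$, and let $g_v(z)$ be the resolvent entry at $v$ of the subtree rooted at $v$. Then
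$$g_v=-\Big(z+\frac1d\sum_{w\text{ child of }v}g_w\Big)^{-1}.\tag{2.6}$$
For fixed $z,z'$ in the upper half-plane $\mathbb C_+$, the empirical law of $(G_{xx}(z),G_{xx}(z'))_x$ converges weakly in probability to the law of $(g_o(z),g_o(z'))$. In particular, the eigenvalue distribution of $H$ converges to the measure $\mu_d$ with Stieltjes transform $m_d:=\mathbb Eg_o$. Let $\varrho_d$ be the density of its absolutely continuous part.

**Theorem 2.5 (Fixed degree).** Fix $d\ge d_0$.

(i) On $I$, the measure $\mu_d$ has no singular continuous part, and its atoms lie in $\Lambda$.

(ii) Let $E\in I\setminus\Lambda$. As $\eta\downarrow0$, $g_o(E+\mathrm i\eta)$ converges in probability to a finite limit $g_o(E)$. If $\eta=\eta_N\to0$ and $N\eta\to\infty$, the empirical law of $(G_{xx}(E+\mathrm i\eta))_x$ converges weakly in probability to the law of $g_o(E)$.

If in addition $N\eta\ge(\log N)^9$ and $\inf_ke^{4k}\operatorname{dist}(E,\Lambda_k)>0$, then $m(E+\mathrm i\eta)\to m_d(E+\mathrm i0)$ in probability. The condition on $E$ holds almost everywhere.

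(iii) The number of nonresonant eigenvalues divided by $N$ converges in probability to $\int_I\varrho_d$. With probability $1-o(1)$, all but $o(N)$ of the other eigenvalues in $I$ belong to $\Lambda$.

One might hope that nonresonant eigenvectors satisfy $\|u\|_\infty\le N^{-1/2+o(1)}$ also for fixed $d$. This is false.

**Proposition 2.6.** There is an absolute constant $c>0$ such that, for every sufficiently large fixed $d$ and large $N$, the expected number of vectors in an orthonormal eigenbasis with $\|u\|_\infty\ge N^{-1/2+c/d^2}$ is at least $cN$.

By Theorem 2.3(iii), for small $\kappa$ and large $d$ the other eigenvalues number less than $cN/2$, so the proposition does concern nonresonant eigenvectors.

**Remark 2.7.** We do not close the gap between the exponents $c/d^2$ and $C/d$, and we do not treat the spectral edges. The powers of $\log N$ are not optimized. In the range of $d$ covered by [10, 15], those papers give smaller errors for $m-m_{sc}$ than (2.2).

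## 3. The weak local semicircle law

### 3.1. Preliminaries

Write $K:=N\eta$. For $T\subset\{1,\dots,N\}$, let $H_T$ be the restriction of $H$ to $T$, and let $H^{(T)}$ be the minor obtained by deleting $T$. Its resolvent $G^{(T)}$ is extended by zero to an $N\times N$ matrix. A superscript $(T)$ on any other quantity means that $G$ is replaced by $G^{(T)}$.

With $h$ the $x$th column of $H$, the Schur and Ward identities read
$$-\frac1{G_{xx}}=z-H_{xx}+\langle h,G^{(x)}h\rangle,\qquad\sum_y|G_{xy}|^2=\frac{\operatorname{Im}G_{xx}}\eta.\tag{3.1}$$
The matrix $G-G^{(T)}$ has rank at most $|T|$ and norm at most $2/\eta$. Bounding its trace norm gives
$$\frac1N\sum_x|G_{xx}-G^{(T)}_{xx}|\le\frac{2|T|}K.\tag{3.2}$$
In the same way, a rank-one perturbation of $H$ changes the diagonal of $G$ by at most $2/K$ on average.

The Stieltjes transform $f$ of a probability measure satisfies $|f'|\le\operatorname{Im}f/\eta$. Hence, for $s\ge1$,
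$$|f(E+\mathrm i\eta)|\le s|f(E+\mathrm is\eta)|,\qquad\operatorname{Im}f(E+\mathrm is\eta)\le s\operatorname{Im}f(E+\mathrm i\eta).\tag{3.3}$$

Fix $b\in(0,1/8]$ such that $\operatorname{Im}m_{sc}\ge2b$ on $\mathbf D$, and set $C_0:=128/b$ and $c_0:=b/256$. The next two lemmas are proved in the Appendix.

**Lemma 3.1.** Let $M$ be a deterministic real symmetric matrix with $0\le M\le1/\eta$ and $N^{-1}\sum_y\min\{M_{yy},1\}\ge b/4$. Let $h=(\chi-v)/\sqrt d$, where $\chi$ has independent Bernoulli($p$) entries and $v\in\mathbb R^N$ is deterministic. If $K\ge24/b$, then
$$\mathbb P\big(\langle h,Mh\rangle\le1/C_0\big)\le2e^{-c_0\min\{d,K\}}.$$

**Lemma 3.2.** Let $k\le N$. For $|T|<k$ and $x\notin T$, let $X(T,x)\ge0$ be a function of $H^{(T)}$ such that $\mathbb E[e^{X(T,x)}\mid H^{(T\cup\{x\})}]\le e^a$. Then, with probability at least $1-e^{-k\varepsilon}$, there is a set $T$ with $|T|<k$ and
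$$\frac1N\sum_{x\notin T}X(T,x)\le a+\varepsilon.$$

For the rest of this section we replace $H$ by $H-pd^{-1/2}\mathbf 1\mathbf 1^{\top}$. This changes $\Theta$ by at most $2/K$. The off-diagonal entries are now centred, and $|H_{xx}|\le p\le1/d$.

Define
$$\Psi(z):=\frac1N\sum_x\min\{\operatorname{Im}G_{xx},1\},\qquad\Omega(z):=\{\Psi(E+\mathrm i\eta')\ge b/2\text{ for all }\eta'\in[\eta,1]\}.$$
Note that $\Psi\ge\operatorname{Im}m_{sc}-\Theta$.

### 3.2. The self-consistent equation on the event $\Omega(z)$

**Proposition 3.3.** There is $\varepsilon_0>0$ such that, for $z\in\mathbf D$ and $d^{-1/2}+K^{-1/2}\le\varepsilon\le\varepsilon_0$,
$$\mathbb P\big(\Omega(z)\cap\{\Theta(z)>C\varepsilon\}\big)\le2e^{-\varepsilon^2K}.$$

*Proof.* Let $k:=\lceil\varepsilon K\rceil$. For sets of size at most $k$, the right side of (3.2) is at most $4\varepsilon$. Let $\Omega_S$ be the event that $\Psi^{(S)}(E+\mathrm i\eta')\ge b/4$ for all $\eta'\in[\eta,1]$. On $\Omega(z)$, it holds for every $|S|\le k$. Below, $S$ stands for $T\cup\{x\}$, and $h$ for the $x$th column of $H$.

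*Step 1: large entries.* Put
$$\phi(g):=\min\{(|g|-C_0)_+,d\},\qquad\Xi:=\frac1N\sum_x\phi(G_{xx}).$$
Condition on $H^{(S)}$ and assume $\Omega_S$. By (3.1), $|G^{(T)}_{xx}|\le1/\langle h,(\operatorname{Im}G^{(S)})h\rangle$. Applying Lemma 3.1 at $E+\mathrm is\eta$ and then (3.3), we find
$$\mathbb P\big(|G_{xx}^{(T)}(z)|>sC_0\mid H^{(S)}\big)\le2e^{-c_0\min\{d,sK\}}\qquad(s\ge1).$$
For $s>1/\eta$ this is trivial, since the event is empty.

Take $s=1+u/C_0$ with $0\le u<d$. Since $K\ge C_0$, we have $\min\{d,sK\}\ge(\min\{d,K\}+u)/2$. Therefore $X(T,x):=\frac{c_0}4\mathbf 1(\Omega_S)\phi(G_{xx}^{(T)})$ satisfies
$$\mathbb E[e^{X(T,x)}\mid H^{(S)}]\le1+2e^{-c_0\min\{d,K\}/2}\le e^{C\varepsilon}.$$
By Lemma 3.2 and (3.2), on $\Omega(z)$ and outside an event of probability $e^{-\varepsilon^2K}$,
$$\Xi^{(S)}\le C_2\varepsilon\quad\text{for all }|S|\le k.\tag{3.4}$$

*Step 2: the quadratic form.* Let $\Pi$ be the radial projection onto the disc of radius $C_0$. It is 1-Lipschitz. Set $\widehat m:=N^{-1}\sum_y\Pi(G_{yy})$, and note that $\operatorname{Im}\widehat m\ge\Psi-\Xi$.

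Condition on $H^{(S)}$ and assume $\Omega'_S:=\Omega_S\cap\{\Xi^{(S)}\le C_2\varepsilon\}$. Then $\operatorname{Im}\widehat m^{(S)}\ge b/8$. Dropping the superscript $(S)$ for the rest of this step, we claim that
$$\mathbb E\min\{|\langle h,Gh\rangle-\widehat m|,1\}\le C\varepsilon.\tag{3.5}$$

Let $B:=\{y:|G_{yy}|>d\}$, so that $p|B|\le2\Xi$. We split the quadratic form into three parts.

- *The block $B\times B$.* With probability at least $1-2\Xi$, the vertex $x$ has no neighbour in $B$. In that case this block contributes at most $p^2|B|/(d\eta)\le2\Xi/K$.

- *The remaining diagonal terms.* Their sum differs from $\sum_yh_y^2\,\Pi(G_{yy})$ by at most $\sum_yh_y^2\,\phi(G_{yy})$, which has mean at most $\Xi$. The sum $\sum_yh_y^2\,\Pi(G_{yy})$ has mean $(1-p)\widehat m$ and variance at most $C/d$.

- *The remaining off-diagonal terms.* Each has an index outside $B$. Their sum is centred, and by the Ward identity its variance is at most
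$$\frac4{N^2\eta}\sum_{y\notin B}\operatorname{Im}G_{yy}\le\frac{4(C_0+\Xi)}K.$$

This proves (3.5).

*Step 3: conclusion.* By (3.1), (3.5) and $\operatorname{Im}\widehat m^{(S)}\ge b/8$, the variable
$$X(T,x):=\mathbf 1(\Omega'_S)\min\big\{|G_{xx}^{(T)}+(z+\widehat m^{(S)})^{-1}|,1\big\}$$
has conditional mean at most $C\varepsilon$. As $e^X\le1+2X$, Lemma 3.2 applies again. Put $\zeta:=-(z+\widehat m)^{-1}$. Using (3.2) to remove the superscripts, we obtain
$$\frac1N\sum_x\min\{|G_{xx}-\zeta|,1\}\le C\varepsilon\tag{3.6}$$
on $\Omega(z)$ and (3.4), outside a further event of probability $e^{-\varepsilon^2K}$.

Since $|\zeta|\le8/b\le C_0$, (3.6) implies $|\widehat m-\zeta|\le C\varepsilon$. Hence
$$|\widehat m-m_{sc}|\,|\widehat m-1/m_{sc}|=|\widehat m^2+z\widehat m+1|\le C\varepsilon.$$
The second factor is at least $b/8$, because $\operatorname{Im}(1/m_{sc})<0$. Thus $|\zeta-m_{sc}|\le C\varepsilon$. Finally,
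$$\min\{|g-\zeta|,d\}\le C\min\{|g-\zeta|,1\}+\phi(g),$$
so (3.4) and (3.6) give $\Theta\le C\varepsilon$. ∎

### 3.3. Initial estimate and conclusion of the proof of Theorem 2.1

Outside an event of probability $e^{-cN}$, the graph has at most $dN$ edges. For the uncentred matrix, Jensen's inequality then gives
$$\operatorname{Im}m(E+\mathrm i)\ge\big(1+N^{-1}\operatorname{Tr}(H-E)^2\big)^{-1}\ge1/7.$$
So $\Psi(E+\mathrm i)\ge1/8$ for the centred matrix, and $\Omega(E+\mathrm i)$ holds.

If $\Omega(E+\mathrm i\eta')$ holds and $\Theta(E+\mathrm i\eta')\le b$, then $\Psi(E+\mathrm i\eta')\ge b$. By (3.3), $\Omega(E+\mathrm i\eta'/2)$ then holds. We apply Proposition 3.3, with $\varepsilon$ a small constant, at each scale $\eta'=2^{-j}\ge\eta$. For $K\ge C$ this gives
$$\mathbb P(\Omega(z)^c)\le e^{-cN}+\sum_{j\ge0:\,2^{-j}\ge\eta}2e^{-cN2^{-j}}\le Ce^{-cK}.$$
One more application, with $\varepsilon=d^{-1/2}+\sqrt{t/K}$, proves the theorem. ∎

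## 4. Proof of Theorem 2.2

From now on $H=A/\sqrt d$ again. For $z\in\mathbf D$ with $K\ge C$, Theorem 2.1 gives $\mathbb P(\Theta>b/4)\le Ce^{-cK}$. On $\{\Theta\le b/4\}$ we have $\Psi^{(x)}\ge b/4$ for every $x$. Hence Lemma 3.1 and (3.1) yield
$$\mathbb P\big(\max_x|G_{xx}|>C_0\big)\le Ce^{-cK}+2Ne^{-c_0\min\{d,K\}}.\tag{4.1}$$
This suffices when $d\ge C\log N$. For smaller $d$ we must locate the large entries.

### 4.1. Traps

**Definition 4.1.** Fix $z$. A vertex $a\in T$ is *free in $T$* if
$$|(Gv)_a|^2\le C_0\operatorname{Im}\langle v,Gv\rangle\quad\text{for all }v\in\mathbb C^N\text{ supported in }T.$$
A nonempty set $T$ is a *trap* if none of its vertices is free in $T$. A trap $T$ is *closed* if $T\cup\{y\}$ is not a trap for any neighbour $y\notin T$ of $T$.

A vertex that is free in $T$ is free in every subset of $T$ containing it. Hence unions of traps are traps. If $\{x\}$ is not a trap, then $|G_{xx}|\le C_0$.

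**Lemma 4.2.** Let $T$ be deterministic, $|T|=k$, and $K\ge C(dk)^4$. Then
$$\mathbb P\big(T\text{ is a trap},\ \Theta\le b/4\mid H_T\big)\le e^{-cdk}.$$

*Proof.* Condition also on $H^{(T)}$. Set
$$M:=\operatorname{Im}G^{(T)},\qquad w_y:=M^{1/2}e_y,\qquad Y:=\{y\notin T:|G^{(T)}_{yy}-m_{sc}|\le b\}.$$
For $y\in Y$ we have $b\le M_{yy}\le2$. By (3.2), $\Theta\le b/4$ implies $|Y|\ge N/2$, which we now assume.

Let $X$ be the set of edges $(a,y)$ with $a\in T$ and $y\notin T$. For $v$ supported in $T$, put $\psi:=(Gv)|_T$. The Schur complement formula gives $v=(H_T-z-H_{TT^c}G^{(T)}H_{T^cT})\psi$. Consequently
$$\operatorname{Im}\langle v,Gv\rangle\ge\frac1d\Big\|\sum_{(a,y)\in X}\psi_aw_y\Big\|^2.\tag{4.2}$$

Let $F_0\subset X$ consist of the edges ending in $Y$, and put $n:=2dk$. Outside an event of probability $2e^{-cdk}$, we have $|X|\le n$ and $|F_0|\ge2dk/5$.

Set $\delta:=b/(8n)$. We prune a set $F$, starting from $F=F_0$. At each stage, let $P$ be the orthogonal projection onto the span of $\{w_y:(a,y)\in X\setminus F\}$. A *step* is one of the following operations:

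1. remove an edge $(a,y)\in F$ with $\|Pw_y\|>\delta$;
2. remove two distinct edges $(a,y),(a',y')\in F$ with $|M_{yy'}|>\delta$.

We continue until no step is possible.

We bound the probability of making at least $\ell:=\lceil dk/10\rceil$ steps. Condition on $X\setminus F_0$, assumed to have at most $n$ elements. The potential edges in $T\times Y$ remain independent. We take a union bound over sequences of $\ell$ steps made of distinct potential edges, giving each edge the weight $p$.

Given the earlier steps of such a sequence, $P$ is determined and has rank at most $2n$. Since $\sum_y\|Pw_y\|^2=\operatorname{Tr}PM\le2n/\eta$, the steps of the first kind have total weight at most
$$pk\,\frac{2n}{\eta\delta^2}=\frac{n^2}{K\delta^2}.$$
Since $\sum_{y\in Y}\sum_{y'}M_{yy'}^2\le2N/\eta$, those of the second kind have total weight at most
$$p^2k^2\,\frac{2N}{\eta\delta^2}\le\frac{n^2}{K\delta^2}.$$
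The sum of the two bounds is at most $Cn^4/K\le1/e$. So the probability in question is at most $e^{-\ell}$.

Outside these events, the final set satisfies $|F|\ge dk/5$. The Gram matrix of the vectors $(1-P)w_y$, indexed by $(a,y)\in F$, has diagonal entries at least $b-\delta^2$. Its off-diagonal entries are at most $2\delta$ in modulus. Hence it is bounded below by $b/2$. Applying $1-P$ inside the norm in (4.2), we get
$$\operatorname{Im}\langle v,Gv\rangle\ge\frac b{2d}\sum_{(a,y)\in F}|\psi_a|^2.$$
Some $a\in T$ lies on at least $d/5$ edges of $F$, and this vertex is free. ∎

**Lemma 4.3.** Let $T$ be a closed trap and $0<\delta\le\min\{3,\operatorname{dist}(z,\operatorname{spec}H_T)\}$. Then, for $x\in T$,
$$|G_{xx}|\le C\delta^{-2}\Big(1+\sum_{a\in T}\deg(a)^2\Big).$$

*Proof.* Let $y\notin T$ be a neighbour of $T$. Some vertex is free in $T\cup\{y\}$, and it cannot belong to $T$. So $y$ is free, and taking $v=e_x$ gives $|G_{yx}|^2\le C_0|G_{xx}|$. The equation $(H_T-z)G_{Tx}=e_x-H_{TT^c}G_{T^cx}$ now yields
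$$\delta|G_{xx}|\le1+\Big(\frac{C_0|G_{xx}|}d\sum_{a\in T}\deg(a)^2\Big)^{1/2}.$$
The claim follows from Young's inequality. ∎

### 4.2. Counting traps

It suffices to prove (2.2) and (2.3) on an $N^{-3}$-net with $O(N^6)$ points. Indeed, $G$ is $\eta^{-2}$-Lipschitz, and all distances in these bounds are at least $\eta$.

Theorem 2.1 with $t=9\log N$ shows that, with probability $1-O(N^{-3})$,
$$\Theta\le C\big(d^{-1/2}+\sqrt{\log N/K}\big)\tag{4.3}$$
on the net, and hence for all $z$ under consideration. In particular $\Theta\le b/4$. If $k_*=0$ and $C_1$ is large, (4.1) finishes the proof. We therefore assume $d\le C_1\log N$.

The expected number of $k$-vertex trees in the graph is
$$\binom Nkk^{k-2}p^{k-1}\le N(ed)^k/k^2.\tag{4.4}$$
With probability at least $1-N^{-2/3}$, the following three properties hold.

- All degrees are at most $C\log N$, by Chernoff's bound.
- We have $\sum_a(1+\deg a)^8\le CNd^8$. Indeed, by the Efron–Stein inequality this sum has variance $O(Nd^{15})$.
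- No connected subgraph with at most $k_*$ vertices has two cycles. Indeed, by (4.4) the failure probability is at most $\sum_{k\le k_*}k^2(ed)^{k+2}/N$, and $(ed)^{k_*}\le N^{1/4}$ when $d_0$ is large.

Fix $z$ in the net. Let $Z_k$ be the largest number of disjoint connected traps with $k$ vertices. The union of $r$ such traps is a trap. So Lemma 4.2 and (4.4) give
$$\mathbb E\big[Z_k(Z_k-1)\cdots(Z_k-r+1)\,\mathbf 1(\Theta\le b/4)\big]\le(Ne^{-c_2dk})^r\tag{4.5}$$
for $k\le2k_*$ and $r\le\lceil9\log N\rceil$. The lemma applies because $(drk)^4=O((\log N)^8)$.

Choose $C_1\ge10/c_2$. Taking $r=1$ shows that $Z_k=0$ for $k_*<k\le2k_*$, with failure probability at most $N^{-9}$ for each $k$. Taking $r=\lceil9\log N\rceil$ shows, with the same failure probability, that
$$Z_k\le r+e\,Ne^{-c_2dk}\le4Ne^{-c_3dk}\qquad(k\le k_*),\tag{4.6}$$
where $c_3:=1/(2C_1)$. We may assume that these statements hold on the whole net.

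Let $\mathcal B$ be the union of all connected traps with at most $k_*$ vertices. Outside $\mathcal B$ we have $|G_{xx}|\le C_0$.

Every connected component $T$ of $\mathcal B$ is a trap with at most $k_*$ vertices. Otherwise, merging its constituent traps one at a time would produce a connected trap of size in $(k_*,2k_*]$. Moreover $T$ is closed. Indeed, if $T\cup\{y\}$ were a trap for a neighbour $y\notin T$, it would have at most $2k_*$ vertices, hence at most $k_*$, and so $y$ would lie in $\mathcal B$.

If $|T|=k$, then $\operatorname{spec}H_T\subset\Lambda_k$. Lemma 4.3 thus applies with $\delta_k:=\operatorname{dist}(z,\Lambda_k)\le3$. This proves the second bound of (2.3). It also gives
$$\sum_{x\in T}|G_{xx}|^2\le Ck^2\delta_k^{-4}\sum_{a\in T}(1+\deg a)^4.$$
By (4.6), the components of size $k$ contain at most $4kNe^{-c_3dk}$ vertices in total. The Cauchy–Schwarz inequality and the bound on the eighth moment of the degrees yield
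$$\frac1N\sum_{x\in\mathcal B}|G_{xx}|^2\le C\sum_{k\le k_*}k^{5/2}d^4e^{-c_3dk/2}\delta_k^{-4}\le e^{-cd}\gamma(z)^{-4}.$$
This proves the first bound of (2.3).

For (2.2), the vertices with $|G_{xx}|\le C_0$ are covered by (4.3). The others lie in $\mathcal B$ and satisfy $|G_{xx}-m_{sc}|\le|G_{xx}|^2$. ∎

## 5. Eigenvector delocalization: Proof of Theorem 2.3

If $Hu=\lambda u$ and $|\lambda-E|\le\eta$, the spectral theorem gives
$$u(x)^2\le2\eta\operatorname{Im}G_{xx}(E+\mathrm i\eta).\tag{5.1}$$
For (i), take $\eta=C\log N/N$ and apply (4.1) on a grid of energies of spacing $\eta$.

For (ii), take $\eta=(\log N)^9/N$ and $E=\lambda$, and combine (5.1) with (2.3). For nonresonant $\lambda$ we also use
$$\operatorname{dist}(\lambda,\Lambda_{k_*})\ge\delta:=e^{-4k_*}/\log N\ge N^{-4C_1/d}/\log N.$$

For (iii), keep this $\eta$ and $\delta$, and set
$$J:=\{E:|E|\le2-\kappa-\delta,\ \gamma(E)\ge2/\log N\}.$$
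By (2.1), $\operatorname{Leb}(I\setminus J)=o(1)$. Since $\gamma$ is $e^{4k_*}$-Lipschitz, every point within distance $\delta$ of $J$ is nonresonant. The Poisson kernel has mass at most $\eta/\delta=o(1)$ outside $[-\delta,\delta]$. Therefore
$$\frac1N\#\{\text{nonresonant eigenvalues}\}\ge\frac1\pi\int_J\operatorname{Im}m(E+\mathrm i\eta)\,\mathrm dE-o(1).\tag{5.2}$$
Now use $\operatorname{Im}m\ge\operatorname{Im}m_{sc}-\Theta$ and (4.3). ∎

## 6. Fixed degree: Proof of Theorem 2.5

For $g,g'$ in the closed upper half-plane, let
$$\rho(g,g'):=\frac{|g-g'|}{|g-\overline{g'}|}\in[0,1],$$
with $0/0:=0$. This quantity is invariant under positive scaling and under $g\mapsto-1/g$. The identity $|g-\overline{g'}|^2=|g-g'|^2+4\operatorname{Im}g\operatorname{Im}g'$ and the Cauchy–Schwarz inequality give
$$\rho\Big(\sum_ig_i,\sum_ig_i'\Big)\le\max_i\rho(g_i,g_i').\tag{6.1}$$
On $\mathbb C_+$, the hyperbolic distance is $\log\frac{1+\rho}{1-\rho}$, and it dominates $|\log\operatorname{Im}g-\log\operatorname{Im}g'|$.

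### 6.1. The singular part: Proof of (i)

Fix $z\in\mathbf D$. Letting $N\to\infty$ in Theorem 2.1 shows that $\mathbb P(\operatorname{Im}g_o\ge b)\ge1/2$.

Let $\nu_v$ be the number of children of $v$. Call $v$ *defective* if $\nu_v>2d$, or if fewer than $d/4$ of its children satisfy $\operatorname{Im}g_w\ge b$. Call $v$ *regular* if neither $v$ nor any of its children is defective. By (2.6), $|g_v|\le4/b$ if $v$ is not defective. If $v$ is regular, it follows that $g_v$ lies in a compact convex set $\mathcal K\subset\mathbb C_+$ depending only on $\kappa$.

Let $T$ be the component of the root in the set of irregular vertices, which is empty if $o$ is regular. Put $W:=\prod_{a\in T}16(1+\nu_a)$. We claim that
$$\mathbb EW\le2.\tag{6.2}$$
Let $W^n$ be the same product restricted to depths less than $n$. Set
$$\alpha_n:=\mathbb E[W^n\mathbf 1(o\text{ defective})],\qquad\beta_n:=\mathbb EW^n-1.$$
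We show by induction that $\alpha_n\le e^{-c_4d}$ and $\beta_n\le1/d$, for a small constant $c_4$. This is clear for $n=0$.

The subtrees at the children of $o$ form a Poisson process. Weighting its law by the product of their values of $W^n$ produces a factor $e^{d\beta_n}\le e$ and a new Poisson process, whose intensity is multiplied by $W^n\ge1$. Denote expectation for the new process by $\widetilde{\mathbb E}$. Under it:

- the number of children has mean in $[d,d+1]$;
- the number of children with $\operatorname{Im}g_w\ge b$ has mean at least $d/2$;
- the number $\nu^{\rm def}$ of defective children has mean $d\alpha_n$.

Poisson tail bounds then give
$$\alpha_{n+1}\le16e\,\widetilde{\mathbb E}[(1+\nu_o)\mathbf 1(o\text{ defective})]\le e^{-c_4d},$$
$$\beta_{n+1}\le\alpha_{n+1}+16e\,\widetilde{\mathbb E}[(1+\nu_o)\nu^{\rm def}]\le\alpha_{n+1}+16e(d+3)d\alpha_n\le1/d.$$
This proves (6.2). In particular, $T$ is almost surely finite.

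Suppose that $T\ne\emptyset$. Mark the vertices of $T$ that have a regular child, and let $\tau$ be the isomorphism class of the resulting marked rooted tree. With $P$ the projection onto the marked vertices, define
$$F_\tau(z):=(H_T-\mathrm iP-z)^{-1}_{oo}.$$
This is the result of running (2.6) on $T$ after replacing, at each marked vertex, the contribution of the regular children by $\mathrm i$.

If $a$ has $n\ge1$ regular children, that contribution lies in $(n/d)\mathcal K$. Its hyperbolic distance from $\mathrm i$ is thus at most $C+\log(dn)$. By (6.1) and induction from the leaves,
$$\operatorname{Im}g_o\le Cd\max_{a\in T}(1+\nu_a)\operatorname{Im}F_\tau\le Cd\,W\,16^{-|\tau|}\operatorname{Im}F_\tau.$$
We bound the right side by its sum over all classes $\tau$ and use (6.2). This gives
$$\operatorname{Im}m_d(z)\le C+Cd\sum_\tau16^{-|\tau|}\operatorname{Im}F_\tau(z)\qquad(z\in\mathbf D).\tag{6.3}$$

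Each $F_\tau$ is rational and is the Stieltjes transform of a probability measure $\sigma_\tau$. The singular part of $\sigma_\tau$ consists of atoms at real eigenvalues of $H_T-\mathrm iP$. The corresponding eigenvectors are annihilated by $P$, so these atoms lie in $\Lambda$.

There are at most $8^k$ classes with $k$ vertices, so $\sigma:=\sum_\tau16^{-|\tau|}\sigma_\tau$ is a finite measure. By (6.3) and Stieltjes inversion, $\mu_d\le Cd\,(\operatorname{Leb}+\sigma)$ on the interior of $I$. The same argument with $\kappa/2$ in place of $\kappa$ covers the endpoints. ∎

### 6.2. Uniqueness on the real axis

**Lemma 6.1.** Let $E\in I$, and write $m_{sc}=m_{sc}(E+\mathrm i0)$. Let $(g,g')$ have law $\mu$ on $\{\operatorname{Im}g\ge0,\ \operatorname{Im}g'\ge0\}\subset\mathbb C^2$. On the same probability space, let $(g_i,g_i')_i$ be a Poisson process of intensity $d\cdot\mu$. Put $\xi:=d^{-1}\sum_ig_i$ and $\xi':=d^{-1}\sum_ig_i'$. Suppose that
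$$g(E+\xi)=g'(E+\xi')=-1\quad\text{almost surely},$$
$$\mathbb E\min\{|g-m_{sc}|,1\}+\mathbb E\min\{|g'-m_{sc}|,1\}\le Cd^{-1/2}.$$
Then $g=g'$ almost surely.

*Proof.* Write $\rho=\rho(g,g')$, $\rho_i=\rho(g_i,g_i')$ and $R:=\mathbb E\rho^2$. By (6.1), $\rho=\rho(\xi,\xi')$ satisfies $\rho^2\le\sum_i\rho_i^2$.

Call a pair *bounded* if both its entries have modulus at most $4/b$. The event
$$\mathcal A:=\{\min\{\operatorname{Im}\xi,\operatorname{Im}\xi'\}<b/4\}$$
has probability at most $e^{-cd}$, and outside it $(g,g')$ is bounded. Adding a point to the process can only destroy $\mathcal A$. So Mecke's formula gives
$$\mathbb E[\rho^2\mathbf 1((g,g')\text{ unbounded})]\le\mathbb E[\rho^2\mathbf 1(\mathcal A)]\le dR\,\mathbb P(\mathcal A).$$
Let $\mathcal A'$ be the event that some $(g_i,g_i')$ is unbounded. Then $\mathbb P(\mathcal A')\le d\,\mathbb P(\mathcal A)$, and Mecke's formula gives
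$$\mathbb E[\rho^2\mathbf 1(\mathcal A')]\le d\,\mathbb E[\rho^2\mathbf 1((g,g')\text{ unbounded})]+dR\,\mathbb P(\mathcal A')\le2d^2R\,\mathbb P(\mathcal A).$$
Thus $\mathcal X:=\mathcal A\cup\mathcal A'$ satisfies
$$\mathbb P(\mathcal X)\le e^{-cd},\qquad\mathbb E[\rho^2\mathbf 1(\mathcal X)]\le e^{-cd}R.\tag{6.4}$$

Put $\Delta:=(g-g')\mathbf 1((g,g')\text{ bounded})$, so that $|\Delta|\le C\rho$. Define $\Delta_i$ in the same way, and let $Y:=d^{-1}\sum_i\Delta_i$. Then
$$\mathbb EY=\mathbb E\Delta,\qquad\mathbb E|Y|^2=|\mathbb E\Delta|^2+d^{-1}\mathbb E|\Delta|^2\le CR.$$
Outside $\mathcal X$ we have $Y=\xi-\xi'$, and hence $\rho\le2|Y|/b$ and $\Delta=gg'Y$.

The first of these relations and (6.4) give $R\le C|\mathbb E\Delta|^2+CR/d+e^{-cd}R$. So $R\le C|\mathbb E\Delta|^2$. The second gives
$$(1-m_{sc}^2)\,\mathbb E\Delta=\mathbb E[(gg'-m_{sc}^2)Y\mathbf 1(\mathcal X^c)]+\mathbb E[(\Delta-m_{sc}^2Y)\mathbf 1(\mathcal X)].$$
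By the Cauchy–Schwarz inequality, the right side is at most $Cd^{-1/4}\sqrt R$ in modulus. Since $|1-m_{sc}^2|=2\operatorname{Im}m_{sc}\ge4b$, we conclude that $R\le Cd^{-1/2}R$. For large $d_0$ this forces $R=0$. ∎

### 6.3. Proof of (ii)

Let $E\in I\setminus\Lambda$ and $z=E+\mathrm i\eta$, where $\eta\to0$ and $N\eta\to\infty$.

*Tightness.* Fix $k$. By Lemma 4.2, (4.4) and Theorem 2.1, the vertex $1$ lies in a connected trap with $k$ vertices with probability at most $e^{-cdk}+o(1)$. Outside this event there are two cases. Either $|G_{11}|\le C_0$, or we can add neighbours to $\{1\}$ one at a time until we reach a closed connected trap with fewer than $k$ vertices.

The ball of radius $k$ about $1$ is a tree with probability $1-o(1)$, and its size is tight. Since $\operatorname{dist}(E,\Lambda_k)>0$, Lemma 4.3 shows that $G_{11}(z)$ is tight.

*Comparison of two scales.* Let $z'=E+\mathrm i\eta'$ be a second such sequence. We claim that
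$$\mathbb E\min\{|G_{11}(z)-G_{11}(z')|,1\}\to0.\tag{6.5}$$
Let $\mu_N$ be the empirical law of $(G_{xx}(z),G_{xx}(z'))_x$. By tightness, along a subsequence it converges in distribution to a random probability measure $\mu$. By (3.2), $\mu_N^{(1)}$ converges jointly with it to the same limit.

The neighbours of $1$ are independent of $H^{(1)}$. So the pairs $(G^{(1)}_{yy}(z),G^{(1)}_{yy}(z'))$, for $y$ adjacent to $1$, converge to a process that is Poisson with intensity $d\cdot\mu$, conditionally on $\mu$.

The off-diagonal terms in the Schur formula (3.1) tend to zero in probability. Indeed, by the Ward identity, the expected number of pairs of neighbours $y\ne y'$ with $|G^{(1)}_{yy}|\le t$ and $|G^{(1)}_{yy'}|>\varepsilon$ is at most $d^2t/(K\varepsilon^2)$, and the diagonal entries are tight.

Finally, by exchangeability, the pair $(G_{11}(z),G_{11}(z'))$ has conditional law $\mu_N$ given $\mu_N$. Pass to a further subsequence along which all these objects converge jointly. Conditionally on $\mu$, the limit satisfies the hypotheses of Lemma 6.1, the last one by Theorem 2.1. This proves (6.5). The argument applies equally along any subsequence of values of $N$.

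*Identification of the limit.* Let $\eta_j,\eta_j'\to0$ be arbitrary, and choose $N_j\to\infty$ sufficiently fast. Local convergence and (6.5) show that $g_o(E+\mathrm i\eta_j)-g_o(E+\mathrm i\eta_j')\to0$ in probability. So the limit $g_o(E)$ exists.

Next, keep the given sequence $\eta$ and let $\eta'\to0$ sufficiently slowly. By local convergence, the empirical law at $z'$ converges to the law of $g_o(E)$. By (6.5), so does the empirical law at $z$.

Under the additional assumptions in (ii), the first bound of (2.3) controls $N^{-1}\sum_x|G_{xx}|^2$. Letting $N\to\infty$ at fixed $\eta$, it also bounds $\mathbb E|g_o(E+\mathrm i\eta)|^2$ uniformly in $\eta$. By uniform integrability, $m(E+\mathrm i\eta)\to\mathbb Eg_o(E)=m_d(E+\mathrm i0)$. The condition on $E$ holds almost everywhere by the argument for (2.1). ∎

### 6.4. Proof of (iii)

Take $\eta=(\log N)^9/N$. By (ii), $\pi^{-1}\operatorname{Im}m(E+\mathrm i\eta)\to\varrho_d(E)$ in probability for almost every $E\in I$. By dominated convergence,
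$$\mathbb E\int_I\big(\varrho_d-\pi^{-1}\operatorname{Im}m\big)_+\,\mathrm dE\to0.$$
So (5.2) yields at least $N(\int_I\varrho_d-o(1))$ nonresonant eigenvalues, with probability $1-o(1)$.

Now fix $\lambda\in\Lambda$. We use Lück's argument [19]. Let $Q$ be the minimal polynomial of the algebraic integer $\sqrt d\lambda$. The product of the nonzero eigenvalues of the integer matrix $Q(A)$ is a nonzero integer. Moreover $\log|Q(x)|\le C_Q(1+x^2)$, and $\operatorname{Tr}A^2\le2dN$ with probability $1-o(1)$.

Hence, for small $\delta$, at most $C_{\lambda,d}N/\log(1/\delta)$ eigenvalues of $H$ lie in $(\lambda-\delta,\lambda+\delta)\setminus\{\lambda\}$. By weak convergence, $\lambda$ has multiplicity at least $N(\mu_d(\{\lambda\})-o(1))$. For large $N$ we also have $\gamma(\lambda)=0$, so these eigenvalues were not counted above.

The total number of eigenvalues in $I$ is at most $N(\mu_d(I)+o(1))$. By (i), the two lower bounds exhaust this total. ∎

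## 7. A lower bound: Proof of Proposition 2.6

In this section $\kappa=1/2$. Let $k:=\lfloor\log N/(4d^2)\rfloor$ and $\eta:=K/N$, where $K\ge6$ is a large absolute constant. Fix $E\in[1/2,1]$ and set $\theta:=\sqrt dE\ge10$. All estimates below are uniform in $E$.

*An amplifying tree.* Define
$$r_n(\vartheta):=\vartheta-\frac{j_n}\vartheta-\frac1{r_{n-1}(\vartheta)}\quad(1\le n\le k),\qquad \frac1{r_0}:=0.$$
Since $\theta\ge10$, we can successively choose integers $j_n\in[0,\theta^2]\subset[0,d]$ such that $r_n(\theta)\in[0.3,0.4]$. For complex $\vartheta$ with $|\vartheta-\theta|\le20^{-k}$, induction gives $|r_n(\vartheta)-r_n(\theta)|\le14^n20^{-k}$ and $1/4\le|r_n(\vartheta)|\le1/2$.

Let $\tau$ be the path $x_1,\dots,x_k$ with $j_n$ leaves attached to $x_n$. A *copy* is a vertex set $T$ that induces $\tau$, and whose only edge to $T^c$ joins $x_k$ to some vertex $y$.

Let $Hu=\lambda u$ with $|\lambda-E|\le7\eta$. On a copy, the eigenvalue equation reads $u(x_{n+1})=r_n(\sqrt d\lambda)u(x_n)$, where $x_{k+1}=y$. Therefore
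$$\|u\|_\infty\ge2^k|u(y)|.\tag{7.1}$$
For $z\in\{E+\mathrm i\eta,E+2\mathrm i\eta\}$, the Schur complement formula gives
$$\Big|\frac1{G_{yy}}-\frac1{G^{(T)}_{yy}}\Big|=\frac1{\sqrt d\,|r_k(\sqrt dz)|}\le\frac4{\sqrt d}.\tag{7.2}$$

*Existence of a good copy.* Call a copy *good* if $|G^{(T)}_{yy}-m_{sc}|\le1/100$ at both of these points, and the component of $y$ in $T^c$ has more than $|T|$ vertices.

Given a copy, the graph on $T^c$ is an Erdős–Rényi graph on $N-|T|$ vertices. By Theorem 2.1, exchangeability, and the size of the giant component, the copy is good with conditional probability at least $1/2$, provided that $K$ and $d$ are large.

We have $|\tau|\le(d+1)k$, and $\tau$ has at most $(d+1)^{|\tau|}$ automorphisms fixing $x_k$. So the expected number $L$ of copies satisfies
$$L\ge(1-o(1))Ne^{-(d+1)|\tau|}\ge\sqrt N.$$
Each good copy is the strictly smaller side of a bridge in its component. Distinct good copies are therefore disjoint and nonadjacent. Hence the number $Z$ of good copies satisfies $\mathbb EZ\ge L/2$ and $\mathbb EZ^2\le L+(1+o(1))L^2$. It follows that $\mathbb P(Z>0)\ge1/5$.

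*Counting eigenvectors.* Let $(\lambda_\alpha,u_\alpha)$ be the eigenpairs, and put $t_\alpha:=\lambda_\alpha-E$. For a good copy, (7.2) implies
$$\frac12\le2\operatorname{Im}G_{yy}(E+\mathrm i\eta)-\operatorname{Im}G_{yy}(E+2\mathrm i\eta)=\sum_\alpha\frac{6\eta^3u_\alpha(y)^2}{(t_\alpha^2+\eta^2)(t_\alpha^2+4\eta^2)}.$$
The terms with $|t_\alpha|>7\eta$ contribute at most $\frac6{53}\operatorname{Im}G_{yy}(E+\mathrm i\eta)\le1/4$. Thus
$$\sum_{|t_\alpha|\le7\eta}u_\alpha(y)^2\ge\eta/6\ge1/N.$$
By (7.1), with probability at least $1/5$ the window $[E-7\eta,E+7\eta]$ contains either more than $\log N$ eigenvalues, or an eigenvalue with $\|u_\alpha\|_\infty^2\ge4^k/(N\log N)$.

Let $\mathcal N$ be the total number of eigenvectors obeying the last inequality. The first alternative occurs on a set of $E$ of measure at most $14K/\log N$, and the second on a set of measure at most $14\eta\mathcal N$. Integrating over $E\in[1/2,1]$ gives $14\eta\,\mathbb E\mathcal N\ge1/10-o(1)$, which proves the proposition. ∎

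## Appendix: Proofs of Lemmas 3.1 and 3.2

*Proof of Lemma 3.1.* Put $\beta:=b/4$, $t:=\min\{d,K\}$ and $\sigma:=\sqrt{t/d}\le1$. Let $\omega$ be an independent centred Gaussian vector with covariance $M$. Since $|1-p+pe^{\mathrm is}|\le e^{-p(1-p)(1-\cos s)}$ and $p\le1/2$,
$$\mathbb Ee^{-t\langle h,Mh\rangle/2}=\mathbb Ee^{\mathrm i\sigma\langle\omega,\chi-v\rangle}\le\mathbb Ee^{-tF/2},\qquad F:=\frac1{N\sigma^2}\sum_y(1-\cos\sigma\omega_y).$$
We have
$$\mathbb EF=\frac1{N\sigma^2}\sum_y\big(1-e^{-\sigma^2M_{yy}/2}\big)\ge\beta/3.$$
Because $1-\cos s=2\sin^2(s/2)$, the function $\sqrt F$ is $(2N)^{-1/2}$-Lipschitz in $\omega$. It is therefore a $(2K)^{-1/2}$-Lipschitz function of a standard Gaussian vector.

The Poincaré inequality gives $\operatorname{Var}\sqrt F\le1/(2K)\le\beta/12$, so $\mathbb E\sqrt F\ge\sqrt\beta/2$. Gaussian concentration then gives $\mathbb P(F\le\beta/16)\le e^{-K\beta/16}$. Hence $\mathbb Ee^{-t\langle h,Mh\rangle/2}\le2e^{-t\beta/32}$. By Markov's inequality,
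$$\mathbb P\big(\langle h,Mh\rangle\le\beta/32\big)\le2e^{-t\beta/64}.\qquad∎$$

*Proof of Lemma 3.2.* For distinct vertices $x_1,\dots,x_k$, set
$$\Sigma:=\sum_{j=1}^kX(\{x_1,\dots,x_{j-1}\},x_j).$$
The terms with index greater than $j$ are functions of $H^{(\{x_1,\dots,x_j\})}$. Conditioning on these minors for $j=1,2,\dots,k$ in turn gives $\mathbb Ee^\Sigma\le e^{ka}$.

Let $\overline\Sigma$ be the average of $\Sigma$ over all such tuples. By Jensen's inequality, $\mathbb Ee^{\overline\Sigma}\le e^{ka}$. So $\overline\Sigma\le k(a+\varepsilon)$ with probability at least $1-e^{-k\varepsilon}$. On the other hand, averaging the $j$th term over $x_j$ first shows that
$$\overline\Sigma\ge k\min_{|T|<k}\frac1N\sum_{x\notin T}X(T,x).\qquad∎$$
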